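# Reducibility of the quantum harmonic oscillator driven by a bounded potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the reducibility problem for the one-dimensional harmonic oscillator driven by a potential that is merely bounded in space. For small quasi-periodic potentials the equation is reducible for almost every frequency in an explicit Diophantine set. For periodic potentials no smallness is needed. We also show that the stronger conclusion of KAM theory, a conjugacy close to the identity, is false in this class.

## 1. The problem and the results

Let $H=\frac12(-\partial_x^2+x^2-1)$ on $L^2(\mathbb R)$, so that $Hh_n=nh_n$ for the Hermite functions $h_n$, $n\ge0$. Put $\mathcal H^r=\operatorname{Dom}(1+H)^{r/2}$. For real $V$, consider

$$i\partial_t\psi=\big(H+V(x,\theta+\omega t)\big)\psi,\qquad \theta\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d,\tag{1}$$

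with propagator $U(t,\theta)$. The equation is *reducible* if there are unitaries $\Phi(\theta)$ and a real diagonal operator $Dh_a=\lambda_ah_a$ such that

$$U(t,\theta)=\Phi(\theta+\omega t)\,e^{-itD}\,\Phi(\theta)^*.\tag{2}$$

**Problem.** Is (1) reducible for most $\omega$ when $V$ is small and regular in $\theta$, but only bounded in $x$?

The stability question goes back to Enss and Veselić (1983). The KAM literature attributes the question for bounded potentials to Eliasson.

### Previous results

After Combescure's work on periodic perturbations (1987), reducibility was proved for small potentials in these classes:

- exponentially decaying potentials (W.-M. Wang, 2008);
- power decay (Grébert–Thomann, 2011) and logarithmic decay (Wang–Liang, 2017);
- smooth symbols and special polynomial or oscillating potentials, possibly unbounded (Bambusi, 2017–18; Bambusi–Grébert–Maspero–Robert, 2018; Liang–Luo, 2021);
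- bounded $V$ with $x\partial_xV$ bounded (Liang–Wang, 2022);
- bounded $V$ with $|\partial_xV|\le C(1+|x|)^\delta$, $\delta<1$ (Haus–Wang, about 2025).

The last is the best result I know for general bounded potentials. This account is from memory, and I could not search the literature.

### New results

Write $V=\sum_kV_k(x)e^{ik\cdot\theta}$, let $|k|$ be the maximum norm, and set
$$\|V\|_s=\sum_k(1+|k|)^s\|V_k\|_{L^\infty}.$$
Fix $\Omega\ge1$ and $\tau=d+1$. For $0<\gamma<1$ let
$$\mathrm{DC}_\gamma=\{\omega\in[-\Omega,\Omega]^d:\ \operatorname{dist}(k\cdot\omega,\mathbb Z)\ge\gamma|k|^{-\tau}\text{ for all }k\ne0\}.$$
Its complement in the cube has measure $O(\gamma)$.

**Theorem 1.** There are $\sigma(d)$, $A(d)$ and $c(d,\Omega)>0$ with the following property. Let $V$ be real with $\|V\|_\sigma<\infty$. The conclusions below hold

- **(a)** for almost every $\omega\in\mathrm{DC}_\gamma$, if $\|V\|_\sigma\le c\gamma^A$;
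- **(b)** for almost every $\omega\in\mathbb R$, if $d=1$, whatever the size of $V$.

1. The Floquet operator $K=-i\omega\cdot\partial_\theta+H+V$ has pure point spectrum.
2. Equation (1) is reducible. The map $\Phi$ is strongly continuous, and it is $C^1$ with values in $\mathcal B(\mathcal H^2,L^2)$.
3. For $0\le r\le2$, the operators $\Phi(\theta)^{\pm1}$ are uniformly bounded on $\mathcal H^r$, and all solutions satisfy $\sup_t\|\psi(t)\|_{\mathcal H^r}\le C_{V,\omega}\|\psi(0)\|_{\mathcal H^r}$.

No decay or continuity in $x$ is assumed. Under their stronger hypotheses, the KAM theorems for bounded potentials also make $\Phi$ close to the identity. That cannot be added here.

**Theorem 2.** There is a real, bounded, smooth $V$, with $\|V_k\|_\infty\le Ce^{-|k|^2}$ and $|\partial_xV|\le C(1+|x|)\log(2+|x|)$, such that the following holds for almost every $\omega$ and every $\varepsilon>0$. Any $\Phi$ satisfying (2) for the potential $\varepsilon V$ fails to be norm continuous on $L^2$, and $\sup_\theta\|\Phi(\theta)-I\|\ge\frac12$.

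So the answer to the problem is yes in the strong topology and no in the norm topology.

### Method and credit

The key idea of Mityagin and Siegl, in the source paper, is to measure a perturbation by its matrix elements in the unperturbed eigenbasis. If these are small near a given energy, the perturbation is small between resolvents there, whatever its norm. For $H$ their local form-subordination condition is $|b(h_m,h_n)|\le C(mn)^{-\alpha}$ with $\alpha>0$. Bounded potentials give only $\alpha=0$.

We apply the idea to the commutator of $V$ with the shift $Sh_n=h_{n+1}$. For every bounded potential, this commutator satisfies the condition with $\alpha=\frac14$ *in mean square* along each diagonal. This does not exclude resonances, but it prevents long chains of them.

Differences along diagonals appear in the Töplitz–Lipschitz method of Eliasson–Kuksin and in the papers of Liang–Wang and Haus–Wang. The multiscale argument borrows from Fröhlich–Spencer, von Dreifus–Klein, Bourgain and Berti–Bolle, with Combes–Thomas weights. Almost-everywhere reducibility in finite dimensions is due to Eliasson and Krikorian.

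## 2. Local subordination in the mean

For complex $v\in L^\infty(\mathbb R)$ put $v_{mn}=\int vh_mh_n$ and $\Delta_{mn}(v)=v_{m+1,n+1}-v_{mn}$.

**Lemma 3.** There is an absolute constant $C$ such that, for integers $l\ge0$ and $N\ge1$,
$$\sum_{m\ge l,\ N\le m+1<2N}|\Delta_{m,m-l}(v)|^2\le C(1+l)\|v\|_\infty^2 .$$

*Proof.* We may assume $l<2N$. Write $n=m-l$. The ladder relations $h_{m+1}'=\sqrt{2(m+1)}\,h_m-xh_{m+1}$ and $h_n'=xh_n-\sqrt{2(n+1)}\,h_{n+1}$ give

$$h_mh_n-h_{m+1}h_{n+1}=\frac{(h_{m+1}h_n)'}{\sqrt{2(m+1)}}-\Big(1-\sqrt{\tfrac{n+1}{m+1}}\Big)h_{m+1}h_{n+1}.\tag{3}$$

The last term has $L^1$ norm at most $l/N$. Its contribution to the sum is $O(l\|v\|_\infty^2)$.

For the first term we use the classical Laguerre formula (Folland, *Harmonic Analysis in Phase Space*, §1.9):
$$\int h_nh_{n+j}e^{i\xi x}dx=\sqrt{\tfrac{n!}{(n+j)!}}\,\Big(\frac{i\xi}{\sqrt2}\Big)^je^{-\xi^2/4}L_n^{(j)}(\xi^2/2).$$
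Let $F=\sum c_nh_nh_{n+l+1}$, summed over our range. Laguerre orthogonality in the variable $\xi^2/2$ gives
$$\int|\xi||\hat F(\xi)|^2d\xi=2\|c\|_{\ell^2}^2 .$$

The function $F'$ lies in the span of $h_j(\sqrt2x)$, $j\le4N$. Hence $\|F''\|_2+\|xF'\|_2\le C\sqrt N\|F'\|_2$. Hölder's inequality on the Fourier side gives $\|F'\|_2\le C\|c\|^{2/3}\|F''\|_2^{1/3}$, so $\|F'\|_2\le CN^{1/4}\|c\|$. Therefore
$$\|F'\|_1\le\|(N+x^2)^{-1/2}\|_2\,\|(N+x^2)^{1/2}F'\|_2\le C\sqrt N\|c\|.$$
By duality, $\sum_n|\int v\,(h_nh_{n+l+1})'|^2\le CN\|v\|_\infty^2$. Now use (3) and $m+1\ge N$. ∎

## 3. Resonances do not form long chains

Fix the exponents
$$b=8(2\tau+4)(3d+3),\quad B=2b+3,\quad A=40\tau B,\quad s=A(B+4),\quad \sigma=s+\tau+3.$$
To an integer scale $\ell$ attach
$$L=\ell^2,\quad T=L^{3d+3},\quad M=T^{2\tau+4},\quad J=M^8=L^b,\quad \ell_+=\ell^B.$$
Assume $\omega\in\mathrm{DC}_\gamma$ and $\|V\|_s\le\Omega$, enlarging $\Omega$ in case (b). In §§3–4, constants depend only on $d$ and $\Omega$. All scales are *large*, meaning $\ell\ge\max(\ell_*(d,\Omega),1/\gamma)$.

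Fourier series identify $K$ with $K^0+V$ on $\ell^2(\mathbb Z^d;L^2(\mathbb R))$, where
$$(K^0u)(k)=(H+k\cdot\omega)u(k),\qquad (Vu)(k)=\sum_{k'}V_{k-k'}u(k').$$
A *rectangle* is a product of finite integer intervals, and $\Box_L=\{|k|\le L\}$. The compression $K_Q$ to a rectangle $Q$ is self-adjoint, bounded below, and has compact resolvent. Moreover

$$\operatorname{spec}K_{Q+y}=\operatorname{spec}K_Q+y\cdot\omega.\tag{4}$$

Put $\beta_{mn}=\sum_k(1+|k|)^s|\Delta_{mn}(V_k)|$, which is symmetric in $m,n$. Call an integer $m\ge0$ *exceptional* if $m=0$, or if $\beta_{m,m-l}>M^{-2}$ for some $0\le l\le\min(m,3M)$.

By Lemma 3 and the inequalities of Minkowski and Chebyshev, each dyadic block contains at most $CM^6$ exceptional integers. Thus

$$\text{an interval of length }R\ge2\text{ contains at most }CM^6\log R\text{ exceptional integers.}\tag{5}$$

Call $\lambda\in\mathbb R$ *regular* if its distance from the exceptional integers exceeds $2M$.

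**Lemma 4.** If $Q\subset\Box_L$ is a rectangle and $\lambda\in\operatorname{spec}K_Q$ is regular, then $\operatorname{dist}(\lambda+1,\operatorname{spec}K_Q)\le CL/M$.

*Proof.* Let $\Pi$ be the spectral projection of $H$ for $[\lambda-M,\lambda+M]$. For indices $m,n\ge0$ in this interval we have $m\ge1$, the $(m,n)$ entry of $[V_k,S]$ is $\Delta_{m-1,n}(V_k)$, and $\beta_{m-1,n}\le M^{-2}$. The Schur test gives
$$\|\Pi[V_Q,S]\Pi\|\le3/M.$$

Let $u$ be a normalized eigenvector for $\lambda$, and let $G=(K_Q-\lambda-1-i)^{-1}$. Since $\|K_Q-H\|\le CL$,
$$\|(1-\Pi)u\|+\|G(1-\Pi)\|\le CL/M.$$
Hence $\|G[V_Q,S]u\|\le CL/M$.

From $HS=S(H+1)$ we get $(K_Q-\lambda-1)Su=[V_Q,S]u$. Let $\rho$ be the distance in question. Since $\|Su\|=1$, the spectral theorem gives
$$\rho(1+\rho^2)^{-1/2}\le\|G(K_Q-\lambda-1)Su\|\le CL/M.$$
As $L/M$ is small, the claim follows. ∎

Let $\Sigma$ be the union of $\operatorname{spec}K_Q$ over all rectangles $Q\subset\Box_L$. A *chain* is a sequence of $J$ distinct sites $y_i\in\mathbb Z^d$ with $|y_{i+1}-y_i|\le2L$.

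**Lemma 5.** For every $E\in\mathbb R$, the set $\{y:\operatorname{dist}(E-y\cdot\omega,\Sigma)<\ell^{-A}\}$ contains no chain.

*Proof.* There are at most $CL^{2d}$ rectangles in $\Box_L$. By min–max, each $K_Q$ has at most $CL^d$ eigenvalues in an interval of length 3. So $\Sigma$ has fewer than $P:=L^{3d+1}$ points in any such interval.

Suppose $(y_i)$ is a chain in the set. Choose $\lambda_i\in\Sigma$ with $|E-y_i\cdot\omega-\lambda_i|<\ell^{-A}\le J^{-2\tau}$. The $\lambda_i$ are distinct, because for $i\ne i'$
$$|(y_i-y_{i'})\cdot\omega|\ge L^{-1}(2LJ)^{-\tau}>2J^{-2\tau}.$$

Split the chain into $J/P$ groups of $P$ consecutive sites. Within a group, the sites differ by at most $T$, and so do the $\lambda_i$. We claim that each group has some $\lambda_i$ within $3M$ of an exceptional integer.

Suppose a group does not, and let $\lambda^*$ be its largest $\lambda_i$. Choose integers $0\le n_i\le T$ with $\lambda_i+n_i\in[\lambda^*,\lambda^*+1)$. Apply Lemma 4 $n_i$ times, starting at $\lambda_i$. The total displacement is at most $2T\le M$, so every eigenvalue encountered is regular. We obtain $\mu_i\in\Sigma$ with
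$$|\mu_i-\lambda_i-n_i|\le CLT/M\le1.$$
These $P$ numbers lie in $[\lambda^*-1,\lambda^*+2]$, so two coincide. For that pair,
$$\operatorname{dist}\big((y_i-y_{i'})\cdot\omega,\mathbb Z\big)\le CLT/M+2J^{-2\tau}<L^{-1}T^{-\tau}.$$
This contradicts $\omega\in\mathrm{DC}_\gamma$ and proves the claim.

All the $\lambda_i$ lie in an interval of length $CLJ$. By (5), at most $CM^6\log J\cdot MP$ of them are within $3M$ of an exceptional integer. Hence $J/P\le CM^7P\log J$, that is, $M\le CP^2\log J$. This is false for large $\ell$. ∎

## 4. Green functions at all scales

Write $G_\Lambda=(K_\Lambda-E)^{-1}$. We propagate the following property.

> $(\mathrm G_\ell)$: For every rectangle $\Lambda$ and real $E$ with $\operatorname{dist}(E,\operatorname{spec}K_\Lambda)\ge\ell^{-A}$,
> $$\|G_\Lambda(y,z)\|\le\ell^{2A}(1+|y-z|/\ell)^{-s}\qquad(y,z\in\Lambda).$$

For $\kappa:\mathbb Z^d\to[0,\infty)$ put $|\kappa|_L=\sum_k\kappa(k)(1+|k|/L)^s$. This norm is submultiplicative under convolution.

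Fix $E$, and let $\Lambda$ be a rectangle or $\mathbb Z^d$. Call $\mathcal G\subset\Lambda$ *controlled* if there are $\kappa',\kappa$ with $|\kappa'|_L\le\ell^{3A}$ and $|\kappa|_L\le\ell^{3A-s}$ such that

$$\|u(y)\|\le\sum_k\kappa'(k)\|f(y+k)\|+\sum_k\kappa(k)\|u(y+k)\|\qquad(y\in\mathcal G)\tag{6}$$

whenever $u:\Lambda\to\mathcal H^2$ is $O((1+|k|)^d)$ in $L^2$ norm and $(K_\Lambda-E)u=f$ componentwise. Functions are extended by zero outside $\Lambda$.

Put $Q_y=\Lambda\cap(y+\Box_L)$. Call $y\in\Lambda$ *resonant* if $\operatorname{dist}(E,\operatorname{spec}K_{Q_y})<\ell^{-A}$.

**Lemma 6.** If $(\mathrm G_\ell)$ holds, the nonresonant sites form a controlled set.

*Proof.* At a nonresonant site,
$$u(y)=\sum_{z\in Q_y}G_{Q_y}(y,z)\Big(f(z)-\sum_{z'\in\Lambda\setminus Q_y}V_{z-z'}u(z')\Big).$$
So (6) holds with $\kappa'=\ell^{2A}1_{\Box_L}$ and
$$\kappa(k)=1_{|k|>L}\,\ell^{2A}\sum_{|j|\le L}(1+|j|/\ell)^{-s}\|V_{j-k}\|_\infty.$$
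For $|k|>L$ we have $1+|k|/L\le(2/\ell)(1+|j|/\ell)(1+|j-k|)$. Thus $|\kappa|_L\le C\ell^{2A+2d-s}$. Also $|\kappa'|_L\le C\ell^{2A+2d}$, and $A>2d$. ∎

**Lemma 7.** Suppose that at scale $\ell$, for every rectangle $\Lambda$ and every $E$, there is a controlled set $\mathcal G$ such that $\Lambda\setminus\mathcal G$ contains no chain. Then $(\mathrm G_{\ell_+})$ holds.

*Proof.* Let $\operatorname{dist}(E,\operatorname{spec}K_\Lambda)\ge\ell_+^{-A}$ and fix $z\in\Lambda$. Call the sites of $\Lambda\setminus\mathcal G$ *bad*.

Join two sites of $\mathbb Z^d$ by an edge if their distance is at most $L$. An edge costs $0$ if it has a bad endpoint, and $1$ otherwise. Let $\rho(y)$ be the least cost of a path from $z$ to $y$, and set $w=(1+\rho)^s$. Then $w(z)=1$, $w$ is constant on $y+\Box_L$ for each bad $y$, and

$$w(y)/w(y')\le(2+|y-y'|/L)^s.\tag{7}$$

A self-avoiding path cannot have $2J$ consecutive edges of cost zero, since their bad endpoints would contain a chain. Hence $|y-z|\le2JL(1+\rho(y))$. As $2JL\le\ell_+$,

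$$w(y)\ge2^{-s}(1+|y-z|/\ell_+)^s.\tag{8}$$

Let $f$ be a unit vector supported at $z$, and put $g=wG_\Lambda f$. Then
$$(K_\Lambda-E)g=f+Xg,\qquad X(y,y')=\big(1-w(y)/w(y')\big)V_{y-y'}.$$
By (7) and the Schur test, $\|X\|\le C$. If $y'$ is bad, then $X(y,y')=0$ for $|y-y'|\le L$. Therefore $\|X1_{\Lambda\setminus\mathcal G}\|\le CL^{-s}$.

Multiplying (6) by $w(y)$ and using (7) and Young's inequality gives
$$\|1_{\mathcal G}\,g\|\le C\ell^{3A}+C\ell^{3A-s}\|g\|.$$
Consequently
$$\ell_+^{-A}\|g\|\le1+\|Xg\|\le C\ell^{3A}+C\ell^{3A-s}\|g\|.$$
Since $\ell^{3A-s}=\ell^{-A}\ell_+^{-A}$, the last term can be absorbed. Thus $\|g\|\le C\ell^{3A}\ell_+^A\le2^{-s}\ell_+^{2A}$, and (8) finishes the proof. ∎

By (4) and Lemma 5, the resonant sites contain no chain. Lemmas 6 and 7 therefore give

$$(\mathrm G_\ell)\Longrightarrow(\mathrm G_{\ell_+})\quad\text{for every large }\ell.\tag{9}$$

**The first scale in case (a).** Let $\ell$ be the least large scale. For suitable $c$ we have $\|V\|_s\le\frac12\ell^{-A}$. With $w(y)=(1+|y-z|)^s$, the Schur test gives $\|wV_\Lambda w^{-1}-V_\Lambda\|\le\|V\|_s$. If $\|G_\Lambda\|\le\ell^A$, a Neumann series yields $\|wG_\Lambda w^{-1}\|\le2\ell^A$. So $(\mathrm G_\ell)$ holds.

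## 5. The first scale for large periodic potentials

Let $d=1$. We verify the hypothesis of Lemma 7 for all sufficiently large $\ell$. Constants here may also depend on $\omega$ and $\|V\|_\sigma$.

Embed $L^2(\mathbb R)$ in $L^2(\mathbb T)$ by $h_n\mapsto e^{in\varphi}$. Extend $H$ to $\mathsf N=-i\partial_\varphi$, and extend each $V_k$ by zero. We use $\|\cdot\|_s$ also for operator-valued functions of $\theta$, where it is an algebra norm.

Fix $\Lambda$ and $E$. Let $y_0$ be a site such that $y_0+\Box_{10L}\subset\Lambda$ and $\lambda=E-y_0\omega$ is regular. Put $\Gamma=(\mathsf N-\lambda-i)^{-1}$.

**Approximation by a multiplication operator.** Let $I=\mathbb Z\cap[\lambda-M,\lambda+M]$ and
$$v_k(\varphi)=|I|^{-1}\sum_{m,n\in I}(V_k)_{mn}e^{i(m-n)\varphi},\qquad v=\sum_kv_ke^{ik\theta}.$$
Each value of $v_k$ is an expectation of $V_k$ in a unit vector independent of $k$. So $\|v_k\|_\infty\le\|V_k\|_\infty$ and $v$ is real.

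For $m,n\in I$, the $(m,n)$ entry of multiplication by $v_k$ is $1-|m-n|/|I|$ times the mean of the corresponding diagonal of $V_k$ in $I\times I$. By regularity, the total variation along this diagonal, summed over $k$ with weights $(1+|k|)^s$, is at most $2/M$. (If $\lambda<0$, all these entries vanish.) Thus
$$\sum_k(1+|k|)^s|(V_k-v_k)_{mn}|\le CM^{-3/4}\quad\text{if }|m-\lambda|,|n-\lambda|\le M^{1/4}.$$
There are $O(M^{1/2})$ such entries, and $|\Gamma|\le M^{-1/4}$ on the other indices. Hence $\|\Gamma^*(V-v)\Gamma\|_s\le CM^{-1/4}$.

**Removing $v$.** Let $\bar v$ be the mean of $v$ over $\mathbb T^2$. Solve $(\omega\partial_\theta+\partial_\varphi)\chi=\bar v-v$ with $\chi$ real and of mean zero. For $k\neq0$,
$$\chi_k(\varphi)=(1-e^{2\pi ik\omega})^{-1}\int_0^{2\pi}e^{ik\omega t}v_k(\varphi+t)\,dt.$$
The Diophantine condition and the equation give $\|\chi\|_{s+2}+\|\partial_\varphi\chi\|_{s+2}\le C$. Set $\Psi=e^{i\chi}$. Then
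$$\Psi^*K\Psi=K^0+\bar v+\widetilde V,\qquad \widetilde V=\Psi^*(V-v)\Psi.$$
Using $\Psi\Gamma=\Gamma(\Psi+[\mathsf N,\Psi]\Gamma)$, we get
$$\|\Psi\|_{s+2}+\|\widetilde V\|_{s+2}\le C,\qquad\|\Gamma^*\widetilde V\Gamma\|_s\le CM^{-1/4}=CL^{-3\tau-6}.$$

**A local inverse.** By the Diophantine condition, at most one $k\in y_0+\Box_{10L}$ has $\operatorname{dist}(k\omega+\bar v-E,\mathbb Z)<L^{-\tau-1}$. Choose a subinterval $Q$ of $10L$ sites avoiding it. The diagonal operator $G^0=(K_Q^0+\bar v-E)^{-1}$ satisfies $\|G^0\|\le L^{\tau+1}$ and $\|\Gamma^{-1}G^0\|\le CL^{\tau+2}$.

For $w(y)=(1+|y-z|)^s$ put $Y=w\widetilde V_Qw^{-1}$. Then $\|Y\|\le C$ and $\|G^0YG^0\|\le CL^{-\tau-2}$. So $\widetilde G=(K_Q^0+\bar v+\widetilde V_Q-E)^{-1}$ exists, and
$$w\widetilde Gw^{-1}=\big(1-(G^0Y)^2\big)^{-1}(G^0-G^0YG^0).$$
It follows that $\|\widetilde G(y,z)\|\le CL^{\tau+1}(1+|y-z|)^{-s}$. Extend $\widetilde G$ by zero outside $Q$.

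**The controlled set.** If $(K_\Lambda-E)u=f$, then $(K-E)u=f+1_{\Lambda^c}Vu$. Solving for $\Psi^*u$ on $Q$ gives
$$u=\Psi\widetilde G\Psi^*f+\Big[\Psi1_{Q^c}\Psi^*+\Psi\widetilde G\Psi^*1_{\Lambda^c}V-\Psi\widetilde G\widetilde V1_{Q^c}\Psi^*\Big]u.$$
The kernels of $\Psi,\Psi^*,V,\widetilde V,\widetilde G$ are all dominated by the convolution kernel $\mu(k)=CL^{\tau+3}(1+|k|)^{-s-2}$. It satisfies $|\mu|_L\le CL^{\tau+3}$ and $|\mu1_{|k|>L}|_L\le CL^{\tau+3-s}$.

Evaluate at one of the $4L$ sites $y$ with $\operatorname{dist}(y,Q^c)>3L$. Each term in the bracket reaches $Q^c$ in at most three jumps, so one jump exceeds $L$. Thus (6) holds with
$$|\kappa'|_L\le CL^{3\tau+9},\qquad|\kappa|_L\le CL^{4\tau+12-s}.$$
These kernels do not depend on $y_0$. The union $\mathcal G$ of all the intervals of $4L$ sites so obtained is therefore controlled.

By (5), among $J$ consecutive sites at most $CM^7\log J=o(J)$ have $E-y\omega$ not regular. So any $J$ consecutive sites of $\Lambda$ include $4L$ consecutive sites of $\mathcal G$. A chain spans at least $J$ sites and cannot jump over these. Hence $\Lambda\setminus\mathcal G$ contains no chain, and Lemma 7 gives $(\mathrm G_{\ell_+})$.

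## 6. Proof of Theorem 1

In both cases, (9) shows that for each $\omega\in\mathrm{DC}_\gamma$ the property $(\mathrm G_{\ell_j})$ holds along some sequence $\ell_j=\ell_0^{B^j}$. Put $L_j=\ell_j^2$.

**Step 1: removing a null set.** For any sufficiently large integer $\ell$, put $L_+=\ell_+^2$. Let $e_1(\omega)\le e_2(\omega)\le\cdots$ be the eigenvalues of $K_{\Box_L}$. By min–max, each is $L$-Lipschitz in each coordinate of $\omega$, and at most $L_+^{4d+5}$ of them lie below $2L_+^{4d+4}$.

Let $\mathcal Z_\ell$ be the set of $\omega\in[-\Omega,\Omega]^d$ for which
$$|e_i(\omega)-e_{i'}(\omega)-k\cdot\omega|<2\ell^{-A}$$
for some $i,i'\le L_+^{4d+5}$ and some $2L<|k|\le2L_+$. In a coordinate where $|k_p|=|k|$, the expression inside the modulus is monotone with slope at least 1 in absolute value. Hence
$$|\mathcal Z_\ell|\le CL_+^{9d+10}\ell^{-A}\le C\ell^{-2}.$$

By Borel–Cantelli, almost every $\omega$ lies in only finitely many $\mathcal Z_\ell$. Fix such an $\omega\in\mathrm{DC}_\gamma$, and discard initial scales so that $\omega\notin\mathcal Z_{\ell_j}$ for all $j$. Constants may now depend on $V$ and $\omega$. For $\Lambda=\mathbb Z^d$ at scale $\ell_j$, (4) gives:

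> $(*)$ If $|E|\le L_{j+1}^{4d+4}$ and $0$ is resonant, then every $y$ with $2L_j<|y|\le2L_{j+1}$ is nonresonant.

**Step 2: pure point spectrum.** We use the generalized eigenfunction expansion (Berezanskii; Poerschke–Stolz–Weidmann, Math. Z. 202, 1989). It states that if $W\ge1$ is self-adjoint and $W^{-1}(K-i)^{-1}$ is Hilbert–Schmidt, then for spectrally almost every $E$ there is a nonzero weak solution of $Ku=Eu$ with $\|W^{-1}u\|<\infty$.

Take $W=(1+|k|)^d$. The hypothesis holds for $K^0$, since $\sum_n|n+k\cdot\omega-i|^{-2}\le C$ uniformly in $k$. It passes to $K$ by the resolvent identity. Testing against basis vectors shows that $u(k)\in\mathcal H^2$ and that the equation holds componentwise.

After translating $u$, which shifts $E$, and rescaling, we may assume $u(0)\ne0$ and $\|u(k)\|\le(1+|k|)^d$. If $|y|\le2L_{j+1}$ and $y$ is nonresonant at scale $\ell_j$, Lemma 6 gives

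$$\|u(y)\|\le(1+2L_{j+1})^dL_j^d\,\ell_j^{3A-s}\le(2L_{j+1})^{-d-2}.\tag{10}$$

So $0$ is resonant for all large $j$. By $(*)$ and (10), $\|u(y)\|\le|y|^{-d-2}$ for large $|y|$. Thus $u$ is an eigenvector. The spectral measure is carried by the countable set of eigenvalues, which proves conclusion 1.

**Step 3: a uniform bound.** Let $Ku=Eu$, with $\|u\|=1$ and $\|u(k)\|$ maximal at $k=0$. Since $\sum\kappa<1$ in (6), the site $0$ is resonant at every scale.

Let $j$ be the least index with $|E|\le L_{j+1}^{4d+4}$. Then $L_j^{d+1}\le C\langle E\rangle^{1/4}$, where $\langle E\rangle=1+|E|$. By $(*)$ and (10), $\|u(y)\|\le|y|^{-d-2}$ for $|y|>2L_j$. Hence

$$\sum_k(1+|k|)\|u(k)\|\le C\langle E\rangle^{1/4}.\tag{11}$$

**Step 4: the conjugacy.** Multiplication by $e^{ik\cdot\theta}$ maps $\ker(K-E)$ onto $\ker(K-E-k\cdot\omega)$, and $k\cdot\omega\ne0$ for $k\ne0$. Choose one eigenvalue in each class modulo $\omega\cdot\mathbb Z^d$, and an orthonormal basis of its eigenspace. This gives eigenfunctions $\phi_a$, with eigenvalues $\lambda_a$, such that $\{e^{ik\cdot\theta}\phi_a\}_{k,a}$ is an orthonormal basis.

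Multiply each $\phi_a$ by a character so that its largest Fourier coefficient is at $0$, adjusting $\lambda_a$. By (11) and the eigenvalue equation, $\phi_a\in C^1(\mathbb T^d;L^2)\cap C(\mathbb T^d;\mathcal H^2)$ and

$$\|\phi_a\|_{C^1}+\sup_\theta\|(H-\lambda_a)\phi_a(\theta)\|\le C\langle\lambda_a\rangle^{1/4}.\tag{12}$$

Taking Fourier coefficients shows that $\langle\phi_a(\theta),\phi_{a'}(\theta)\rangle=\delta_{aa'}$ for every $\theta$.

If $\langle\lambda_a\rangle\le R$, then (12) places at least half the mass of $\phi_a(\theta)$ on the first $CR$ Hermite functions. By Bessel's inequality there are $O(R)$ such indices. Thus

$$\sum_a\langle\lambda_a\rangle^{-3/2}<\infty.\tag{13}$$

Also $|n-\lambda_a|\,|\langle h_n,\phi_a(\theta)\rangle|\le C\langle\lambda_a\rangle^{1/4}$. So for each $n$ the series $\sum_a|\langle h_n,\phi_a(\theta)\rangle|^2$ converges uniformly. Its sum is continuous, is at most 1, and has mean 1 by Parseval. It therefore equals 1 everywhere, and $\{\phi_a(\theta)\}$ is an orthonormal basis for every $\theta$.

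Number the indices $a=0,1,\dots$ by increasing $|\lambda_a|$. Set $\Phi(\theta)h_a=\phi_a(\theta)$ and $Dh_a=\lambda_ah_a$. Then $\Phi$ is unitary and strongly continuous. Since $e^{-i\lambda_at}\phi_a(\theta+\omega t)$ solves (1), identity (2) holds.

**Step 5: Sobolev bounds.** On finite combinations of the $h_a$, write $\Phi^*H\Phi=D+Y(\theta)$. By (12) and (13),
$$\|Y(\theta)(D+i\mu)^{-1}\|^2\le C\sum_a\frac{\langle\lambda_a\rangle^{1/2}}{\lambda_a^2+\mu^2}\le\frac14$$
for large $\mu$, uniformly in $\theta$. By Kato–Rellich, $\Phi^*H\Phi$ and $D$ have the same domain and uniformly equivalent graph norms. Min–max, applied to their squares, gives $\langle\lambda_a\rangle\asymp1+a$. So $\operatorname{Dom}D=\mathcal H^2$.

Thus $\Phi^{\pm1}$ are uniformly bounded on $\mathcal H^2$. Interpolation and (2) give conclusion 3. Finally, (12) and (13) show that $\Phi(\theta)(1+H)^{-1}$ is $C^1$ in Hilbert–Schmidt norm, which completes conclusion 2. ∎

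## 7. Proof of Theorem 2

We place every member of a dense family of two-level systems at high energies.

**Step 1: the potential.** Write $x=\sqrt{2N+1}\cos\varphi$ and $\alpha_N=\frac{2N+1}4(\sin2\varphi-2\varphi)+\frac{3\pi}4$. At fixed $x$ one has $\partial_N\alpha_N=-\varphi$. The Plancherel–Rotach formula (Szegő, *Orthogonal Polynomials*, Theorem 8.22.9) therefore gives, for fixed $j$,
$$h_{N+j}(x)\,|dx/d\varphi|^{1/2}=\sqrt{2/\pi}\,\sin(\alpha_N-j\varphi)+o(1)$$
as $N\to\infty$, locally uniformly in $\varphi\in(0,\pi)$.

Choose $\chi_p\in C_c^\infty((0,\pi)\setminus\{\pi/2\})$ with $0\le\chi_p\le1$ and $\int_0^\pi(1-\chi_p)\to0$. Let $W_p(x)=-2\chi_p(\varphi)\cos2\alpha_N$, extended by zero. It is supported in $X_p=\sqrt{2N+1}\cos(\operatorname{supp}\chi_p)$.

Since $\partial_\varphi\alpha_N=-(2N+1)\sin^2\varphi$, oscillating terms tend weakly to zero. Hence, as $N\to\infty$,
$$\int W_ph_{N+j}h_{N+j'}\to\frac1\pi\int_0^\pi\chi_p\cos((j+j')\varphi)\,d\varphi,\qquad\int_{X_p}h_{N+j}^2\to\frac{|\operatorname{supp}\chi_p|}\pi .$$

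On $X_p$ we have $|x|\ge c_p\sqrt N$ and $|W_p'|\le C_p\sqrt N$. So we can choose $N=N_p\to\infty$ inductively such that:

- the $X_p$ are disjoint and escape to infinity;
- both limits are attained to within $1/p$ for $|j|,|j'|\le p$;
- $|W_p'|\le|x|\log|x|$ on $X_p$.

Let $(f_p)$ list, each infinitely often, the functions

$$f(\theta)=a+\eta\cos k\theta_1,\qquad k\ge1,\quad0\le a\le1,\quad0\le\eta\le e^{-k^2},\tag{14}$$

with $k$ an integer and $a,\eta$ rational. Then $V=\sum_pf_p(\theta)W_p(x)$ has the stated regularity.

**Step 2: the limit systems.** Identify $h_{N_p+j}$ with the basis vector $\mathbf e_j$ of $\ell^2(\mathbb Z)$. Let $V^{(p)}(\theta)$ be the resulting matrix of $V$, extended by zero. Put $\mathsf N\mathbf e_j=j\mathbf e_j$ and $\mathsf R\mathbf e_j=\mathbf e_{-j}$.

Take any $f$ of the form (14), with real $a,\eta$, and a subsequence along which $f_p\to f$. The mass of $h_{N_p+j}$ outside $X_p$ tends to zero, so Step 1 gives $V^{(p)}(\theta)\to f(\theta)\mathsf R$ weakly.

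Let $\psi_p$ solve $i\dot\psi_p=(\mathsf N+\varepsilon V^{(p)}(\theta+\omega t))\psi_p$ with fixed, finitely supported data. Taking difference quotients in time gives $\|\dot\psi_p(t)\|\le C(1+|t|)$. The equation then bounds $\|\mathsf N\psi_p(t)\|$ in the same way. By Arzelà–Ascoli, a subsequence converges in $\ell^2$, locally uniformly in $t$.

The limit solves the equation with potential $\varepsilon f\mathsf R$. For $j\geq1$, its coordinates $\pm j$ form a closed system with Hamiltonian
$$\begin{pmatrix}j&\varepsilon f(\theta+\omega t)\\ \varepsilon f(\theta+\omega t)&-j\end{pmatrix}.$$
If $U_{j,f}$ is the propagator of this system, it follows that

$$\|U(t,\theta)-U(t,\theta')\|\ge\|U_{j,f}(t,\theta)-U_{j,f}(t,\theta')\|.\tag{15}$$

**Step 3: resonance.** By symmetry assume $\xi=\omega_1/2>0$. For almost every $\xi$, the odd-indexed partial quotients of its continued fraction are unbounded, because the square of the Gauss map is ergodic. The convergents $j/k<\xi$ then make $(k\xi)^2-j^2$ positive and arbitrarily small. So for each $\varepsilon>0$ there are arbitrarily large $k$, with $j\ge1$ and $a\in[0,1]$, such that
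$$k\omega_1=2\nu,\qquad\nu=\sqrt{j^2+\varepsilon^2a^2}.$$

For $\eta=0$ the two-level Hamiltonian has eigenvalues $\pm\nu$. In a suitable real eigenbasis, the off-diagonal entries of $\mathsf R$ equal $j/\nu$. In the interaction picture, the Hamiltonian is $\eta$ times a periodic matrix with mean
$$\frac{\varepsilon j}{2\nu}Z_\theta,\qquad Z_\theta=\begin{pmatrix}0&e^{-ik\theta_1}\\e^{ik\theta_1}&0\end{pmatrix}.$$
By first-order averaging, its propagator at time $\pi\nu/(\varepsilon j\eta)$ tends to $e^{-i\pi Z_\theta/2}=-iZ_\theta$ as $\eta\to0$. This matrix changes sign when $\theta_1$ increases by $\pi/k$. So (15) gives
$$\sup_t\ \sup_{|\theta-\theta'|\le\pi/k}\|U(t,\theta)-U(t,\theta')\|=2 .$$

If (2) holds, it follows that $\sup_{|\theta-\theta'|\le\pi/k}\|\Phi(\theta)-\Phi(\theta')\|\ge1$ for arbitrarily large $k$. Hence $\Phi$ is not norm continuous, and $\sup_\theta\|\Phi(\theta)-I\|\ge\frac12$. ∎
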